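\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Decay Rates with Rough Damping]{High-Gain Stability and Sharp Decay Rates for Waves with Rough Damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger and wave equations with a bounded measurable damping which is positive near the boundary of a Euclidean domain and otherwise arbitrary. We show that the Schr\"odinger equation with gain $\mu$ decays at an exponential rate of order at least $\mu^{-1/2}$. We apply the underlying estimate to waves on cylinders and tori with cross-sections of any dimension, and obtain the decay rate $t^{-2/3}$ for every such transverse damping. Both exponents are optimal. In particular, the general rate $t^{-1/2}$ of Anantharaman and L\'eautaud is never sharp in this class. The proofs are based on a new interpolation inequality for the Helmholtz operator. We conclude with examples, including a lower bound for the error in the large coupling limit.
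\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the slowest decay that a rough damping coefficient can produce in two basic models. The first is the Schr\"odinger equation
\begin{equation}\label{eq:Sch}
\partial_tu=i\Delta u-\mu b(x)u
\end{equation}
on an open set $\Omega\subset\R^d$, where $\mu\ge1$ is a gain parameter. The second is the wave equation
\begin{equation}\label{eq:wave}
\partial_t^2w-\Delta w+b(x)\partial_tw=0,\qquad (x,y)\in\Omega\times N,
\end{equation}
where $N$ is a compact Riemannian manifold. Periodic boundary conditions are allowed, so \eqref{eq:wave} includes flat tori. The function $b\ge0$ is bounded and measurable, and it is bounded away from zero outside a compact set $K\subset\Omega$. We assume nothing else about it. It can be, for instance, the indicator function of a set with a fractal boundary or with infinitely many thin components.

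A strong damping reflects waves. If $b$ is the indicator function of a smooth set, then a wave in \eqref{eq:Sch} only enters this set to the depth $\mu^{-1/2}$, and it loses energy at a rate of the same order. This is the classical \emph{skin effect}. Separation of variables in \eqref{eq:wave} leads to the same stationary problem with the frequency in the role of $\mu$, and the skin effect then limits the decay of classical solutions to $t^{-2/3}$. Our question is whether an irregular damping can absorb less than a smooth wall does.

For \eqref{eq:wave} this belongs to a problem posed by Anantharaman and L\'eautaud~\cite{AL14}. Following earlier work in~\cite{LR05,BH07}, they showed that observability of the Schr\"odinger group implies the rate $t^{-1/2}$ for every bounded damping. They asked whether this rate is optimal, and how the rate depends on the damping when the latter is invariant in one direction~\cite[Sec.~2C, Questions 2 and 3]{AL14}. The rate $t^{-2/3}$ is sharp for the indicator function of a strip, by Nonnenmacher's appendix to~\cite{AL14} and by~\cite{Sta17}. Profiles comparable to a power of the distance to a strip were treated in~\cite{Kle19,DK20}, and dampings vanishing at a prescribed order on a submanifold in~\cite{LL17,BZu15}. Kleinhenz and Wang~\cite{KW22} realised the rates between $t^{-1/2}$ and $t^{-2/3}$ with \emph{unbounded} invariant dampings, and pointed out that no bounded example was known. More recently Shin~\cite{Shi26} studied measurable transverse dampings through their local mass. Deng~\cite{Den26} improved the resolvent bound $O(\abs\lambda)$ behind the rate $t^{-1/2}$ to $o(\abs\lambda)$ for all nonzero bounded dampings on the standard two-torus. To our knowledge, no exponent better than $1/2$ has been available for general bounded $b$ in \eqref{eq:wave}, even when $d=1$.

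For \eqref{eq:Sch}, the abstract comparison of two gains gives a decay rate of order $\mu^{-1}$. Chorfi and Ouzahra~\cite{CO26} prove this for a general class of damped contraction semigroups, and ask when the true rate is also of this order.

We show that the smooth wall is the worst case in both problems. In the first part of the paper we prove the estimate
\begin{equation}\label{eq:introres}
\sup_{E\in\R}\,\norm{(-\Delta-E-i\mu b)^{-1}}\le C\mu^{1/2},\qquad\mu\ge1,
\end{equation}
where $C$ does not depend on the values of $b$ in $K$, other than through the upper bound for $b$. It follows that \eqref{eq:Sch} decays like $e^{-ct/\sqrt\mu}$. In the second part we prove that the energy $\mathcal E(t)$ of every classical solution of \eqref{eq:wave} satisfies
\[
\mathcal E(t)^{1/2}=O(t^{-2/3}).
\]
The same holds for dampings which depend on $y$ but are comparable to $b(x)$. Neither exponent can be improved. This settles the optimality question of~\cite{AL14} for bounded invariant dampings of the above kind, in every dimension. We do not address dampings with arbitrary dependence on $y$.

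As in~\cite{BZ04,AL14,CPSST23}, we combine the dissipation identity with a Hautus-type estimate for the undamped operator. The usual Hautus test measures the residual $g=\Delta u+Eu$ in $L^2$, and this gives $\mu$ in place of $\mu^{1/2}$ in \eqref{eq:introres}. However, the dissipation also controls $\int\abs{u}\abs{g}$, and we use this through the inequality
\begin{equation}\label{eq:introineq}
\norm{u}^2\le C_dR^3\Bigl(\int\abs u\abs g\Bigr)^{1/2}\norm{g}
\end{equation}
for functions supported in a ball of radius $R$. We derive \eqref{eq:introineq} from Rellich's identity. Multipliers of this type were used in~\cite{DK20}, where the error terms are controlled by the profile of $b$. In our case $b$ may be concentrated near the zero set of $u$, and we need a bound for the energy near this set. For exact eigenfunctions, Sogge and Zelditch~\cite{SZ12} bounded the integral of $\abs{\nabla u}^2$ over the nodal set. Our Proposition~\ref{prop:zero} is a counterpart for rough residuals. Its proof uses the Gaussian form~\cite{Caf93} of the Alt--Caffarelli--Friedman monotonicity argument~\cite{ACF84}. Versions of that argument with bounded residuals are due to Caffarelli, Jerison and Kenig~\cite{CJK02}, whereas here $ug$ is only controlled in $L^1$.

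Section~\ref{sec:not} contains our assumptions and two known stability criteria. The interpolation inequality is proved in Section~\ref{sec:helm}. We treat \eqref{eq:Sch} in Section~\ref{sec:gain} and \eqref{eq:wave} in Section~\ref{sec:cyl}. In Section~\ref{sec:ex} we discuss tori, the optimality of the exponents, and large real potentials. Three auxiliary lemmas are proved in Appendix~\ref{app}.

\section{Notation and Assumptions}\label{sec:not}

We write $\norm{\cdot}$ for $L^2$-norms and operator norms, $B(x,r)$ for open balls, and $r_\pm=\max\{\pm r,0\}$ for $r\in\R$. The heat semigroup on $\R^d$ is denoted by $P_t$. Its kernel is $(4\pi t)^{-d/2}e^{-\abs{x}^2/4t}$. The notation $f\lesssim g$ means $f\le Cg$. In Section~\ref{sec:helm} the constants depend only on $d$. In the later sections they may also depend on $\Omega$, $K$ and $\beta$ below, but not on $\mu$ or $E$.

\begin{assumption}\label{ass}
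The set $\Omega\subset\R^d$, $d\ge1$, is open, and $V$ is a closed subspace of $H^1(\Omega)$ containing $H_0^1(\Omega)$. The operator $A$ is the self-adjoint operator on $L^2(\Omega)$ associated with the form $\int_\Omega\abs{\nabla u}^2$ on $V$. The function $b:\Omega\to[0,1]$ is measurable, and $b\ge\beta$ on $\Omega\setminus K$ for some $\beta>0$ and some compact $K\subset\Omega$.
\end{assumption}

The assumption covers Dirichlet and Neumann conditions, periodic conditions on a cube, and the case $\Omega=\R^d$. Every $u\in D(A)$ belongs to $H^2_{\rm loc}(\Omega)$ and satisfies $Au=-\Delta u$.

We pass from resolvent bounds to decay rates using the following two results. The second is a consequence of the Borichev--Tomilov theorem~\cite{BT10}.

\begin{theorem}[{\cite[Thm.~1.3]{Wei21}}]\label{thm:Wei}
Let $G$ generate a contraction semigroup on a Hilbert space. If $\norm{(i\omega-G)u}\ge\Psi\norm u$ for all $\omega\in\R$ and $u\in D(G)$, then $\norm{e^{tG}}\le e^{\pi/2-\Psi t}$ for $t\ge0$.
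\end{theorem}

\begin{theorem}[{\cite[Prop.~2.4]{AL14}}]\label{thm:AL}
Let $S\ge0$ be a self-adjoint operator with compact resolvent and let $a\ge0$ be a bounded operator. Assume that $a^{1/2}\varphi\ne0$ for every eigenvector $\varphi$ of $S$. For a solution of $w''+Sw+aw'=0$ with $(w(0),w'(0))=(w_0,w_1)$ denote $\mathcal E(t)=\frac12(\norm{S^{1/2}w(t)}^2+\norm{w'(t)}^2)$, and let $\alpha>0$. There exists $C>0$ such that
\begin{equation}\label{eq:rate}
\mathcal E(t)^{1/2}\le Ct^{-\alpha}\bigl(\norm{Sw_0+aw_1}+\norm{S^{1/2}w_1}\bigr),\qquad t>0,
\end{equation}
for all $(w_0,w_1)\in D(S)\times D(S^{1/2})$ if and only if $\norm{(S-\lambda^2+i\lambda a)^{-1}}=O(\abs\lambda^{1/\alpha-1})$ as $\lambda\to\pm\infty$.
\end{theorem}

\section{Estimates for the Helmholtz Operator}\label{sec:helm}

\subsection{Energy Near the Zero Set}

The following proposition is the main technical step. It bounds the energy in the region where the linearisation of $u$ has a zero within the distance $\eta$.

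\begin{proposition}\label{prop:zero}
Let $u\in C_c^\infty(\R^d)$ be real-valued, let $k>0$, and denote $g=\Delta u+k^2u$. Then for every $\eta>0$
\[
\int_{\{\abs u\le\eta\abs{\nabla u}\}}\abs{\nabla u}^2\lesssim\eta k^3\norm u^2+\int\abs{ug}+\eta^2\norm g^2 .
\]
\end{proposition}

\begin{proof}
Replacing $u$ by $u(\cdot/k)$ and $\eta$ by $k\eta$, we can assume $k=1$. Denote $q=\abs{ug}$ and $X=\int q$. Since $\norm{\nabla u}^2\le\norm u^2+X$, the claim holds for $\eta>1/2$. Let $\eta\le1/2$.

\emph{Step 1: Reduction to points where $u$ is almost affine.}
Let $m(x)$ and $p(x)$ be the averages of $u$ and $\nabla u$ over $B_x=B(x,10\eta)$, and let $e(x)^2$ be the average of $\eta^2\abs{\nabla^2u}^2$ over $B_x$. If $\ell_x(y)=m(x)+p(x)\cdot(y-x)$, then Poincar\'e's inequality gives
\begin{equation}\label{eq:poinc}
\int_{B_x}\Bigl(\eta^{-2}\abs{u-\ell_x}^2+\abs{\nabla u-p(x)}^2\Bigr)\,dy\lesssim\eta^de(x)^2 .
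\end{equation}
The averaging kernel is even. Plancherel's theorem therefore shows that the function $r=e+\abs{\nabla u-p}+\eta^{-1}\abs{u-m}$ satisfies
\[
\norm r^2\lesssim\eta^2\norm{\Delta u}^2\lesssim\eta\norm u^2+\eta^2\norm g^2 .
\]
For a constant $\eps\in(0,1/4)$, fixed below, define
\[
Z=\bigl\{x\in\R^d: p(x)\ne0,\ \abs{m(x)}\le2\eta\abs{p(x)},\ e(x)\le\eps\abs{p(x)}\bigr\}.
\]
Suppose that $\abs u\le\eta\abs{\nabla u}$ and $r<\frac\eps2\abs{\nabla u}$ at a point $x$. Then $\abs p\ge\frac78\abs{\nabla u}$ and $\abs m\le\frac98\eta\abs{\nabla u}$ at $x$, and hence $x\in Z$. The integral in the claim is thus at most $4\int_Z\abs p^2+4\eps^{-2}\norm r^2$.

For $s\in2^\Z$ we denote
\[
Z_s=\{x\in Z:s\le\abs{p(x)}<2s\},\qquad n_s=s^2\one_{Z_s},\qquad n=\sum_sn_s,
\]
and we always write $\sigma=\eta s$. It remains to prove that
\begin{equation}\label{eq:goal}
\int n\lesssim\eta\norm u^2+X .
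\end{equation}

Let $x\in Z_s$ and fix a sign. The slab $\{2\sigma\le\pm\ell_x\le3\sigma\}$ has thickness at least $\eta/2$, and both of its faces are within the distance $5\eta$ of $x$. Its intersection with $B_x$ therefore has measure $\gtrsim\eta^d$. By \eqref{eq:poinc}, the set of $y\in B_x$ where $\abs{u-\ell_x}\ge\sigma$ or $\abs{\nabla u-p(x)}\ge s/2$ has measure $\lesssim\eps^2\eta^d$. We fix $\eps=\eps(d)$ so small that the set
\[
\bigl\{y\in B_x:\sigma<\pm u(y)<4\sigma,\ \abs{\nabla u(y)}>s/2\bigr\}
\]
has measure $\gtrsim\eta^d$. Denote $w_s^\pm=\abs{\nabla u}^2\one_{\{\sigma<\pm u<4\sigma\}}$. The kernel of $P_{\eta^2}$ is $\gtrsim\eta^{-d}$ on $B(0,10\eta)$, and the sets $Z_s$ are disjoint. Hence there exists $C_1=C_1(d)$ such that for both signs
\begin{equation}\label{eq:dom}
n_s\le C_1P_{\eta^2}w_s^\pm,\qquad n\le C_1P_{\eta^2}\abs{\nabla u_\pm}^2,\qquad\sigma^2\one_{Z_s}\le C_1P_{\eta^2}(u_\pm^2).
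\end{equation}

\emph{Step 2: A bound for $n_s$ on cubes.}
Denote $q_s=\sigma\abs g\one_{\{\abs u>\sigma\}}$, so that $\sum_sq_s\le2q$. Let $\mathcal B$ and $\mathcal B_s$ be the sets which Lemma~\ref{lem:max} associates with the pairs $(6C_1P_{\eta^2}q,\,n)$ and $(6C_1P_{\eta^2}q_s,\,n_s)$, respectively. Then
\begin{equation}\label{eq:bad}
\sum_s\int_{\mathcal B\cup\mathcal B_s}n_s\le\int_{\mathcal B}n+\sum_s\int_{\mathcal B_s}n_s\lesssim X .
\end{equation}
We call the points of $Z_s\setminus(\mathcal B\cup\mathcal B_s)$ \emph{good}. For a good point $x\in Z_s$ define
\[
H_\pm(t)=P_t(u_\pm^2)(x),\qquad D_\pm(t)=P_t\abs{\nabla u_\pm}^2(x),\qquad H(t)=\min\{H_+(t),H_-(t)\}.
\]
Lemma~\ref{lem:max}, the semigroup property and \eqref{eq:dom} imply that for $t>\eta^2$ and for both signs
\begin{equation}\label{eq:good}
P_tq(x)\le\tfrac16D_\pm(t),\qquad P_tq_s(x)\le\tfrac16P_tw_s^\pm(x).
\end{equation}

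The function $u_\pm^2$ belongs to $W^{2,\infty}$, and $\Delta(u_\pm^2)=2\abs{\nabla u_\pm}^2\pm2u_\pm g-2u_\pm^2$. Consequently, for $t>\eta^2$
\begin{equation}\label{eq:ode}
H_\pm'(t)\ge2D_\pm(t)-2P_tq(x)-2H_\pm(t)\ge\tfrac53D_\pm(t)-2H_\pm(t).
\end{equation}
In particular, $e^{2t}H_\pm(t)$ is non-decreasing for $t\ge\eta^2$. By \eqref{eq:dom} we also have $H_\pm(t)\gtrsim\sigma^2$ on $[\eta^2,1]$.

Let $\phi$ be the $C^{1,1}$ function which vanishes on $(-\infty,\sigma]$ and satisfies $\phi''=\one_{(\sigma,4\sigma)}$. Then $0\le\phi'\le3\sigma\one_{(\sigma,\infty)}$ and $0\le\phi(\pm u)\le3\sigma u_\pm$. The chain rule gives
\[
\Delta\bigl(\phi(\pm u)\bigr)=w_s^\pm\pm\phi'(\pm u)(g-u)\ge w_s^\pm-3q_s-3\sigma u_\pm .
\]
Let $4\eta^2\le T\le1$. We apply $P_t$ at $x$, integrate over $[\eta^2,T]$ and use \eqref{eq:good} to obtain
\[
\frac12\int_{\eta^2}^TP_tw_s^\pm(x)\,dt\le3\sigma P_Tu_\pm(x)+3\sigma\int_{\eta^2}^TP_tu_\pm(x)\,dt\lesssim\sigma H_\pm(T)^{1/2}.
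\]
Here we used that $P_tu_\pm(x)\le H_\pm(t)^{1/2}\lesssim H_\pm(T)^{1/2}$. Since both signs are allowed, \eqref{eq:dom} yields $\int_0^{T-\eta^2}P_tn_s(x)\,dt\lesssim\sigma H(T)^{1/2}$. Restricting this integral to $[T/2,3T/4]$, we conclude that
\begin{equation}\label{eq:cube}
\int_Qn_s\lesssim\sigma H(T)^{1/2}\,T^{d/2-1}
\end{equation}
for every cube $Q$ which contains the good point $x\in Z_s$ and has side length at most $\sqrt T$.

\emph{Step 3: Points where the residual is significant.}
Let $M_0$ be the constant in Lemma~\ref{lem:gauss} and let $\theta=1/(4M_0)$. We write $\tau=t/\eta^2$. A good point $x\in Z_s$ is called \emph{exceptional at time} $t\in[4\eta^2,1]$ if
\begin{equation}\label{eq:exc}
H(t)\ge\tau^{4\theta}\sigma^2\qquad\text{and}\qquad tP_tq(x)\ge\tau^{-\theta}H(t).
\end{equation}
Fix $j\ge1$ with $t_j=4^j\eta^2\le1$, and divide $\R^d$ into a grid of cubes $Q$ of side length $\sqrt{t_j}$. Denote
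\[
\Gamma_Q=\sup\{tP_tq(x):x\in Q,\ t_j\le t\le4t_j\}.
\]
The Gaussian decay of the kernel implies $\sum_Q\Gamma_Q\,t_j^{d/2-1}\lesssim X$.

Suppose that $Q$ contains a point of $Z_s$ which is exceptional at some time $t\in[t_j,4t_j]$. By \eqref{eq:exc}, at this point
\[
H(t)\lesssim4^{j\theta}\Gamma_Q\qquad\text{and}\qquad\sigma\lesssim4^{-2j\theta}\bigl(4^{j\theta}\Gamma_Q\bigr)^{1/2}.
\]
The first bound and \eqref{eq:cube} give $\int_Qn_s\lesssim\sigma(4^{j\theta}\Gamma_Q)^{1/2}t_j^{d/2-1}$. The values of $\sigma$ form a geometric sequence. By the second bound, the sum of $\int_Qn_s$ over all such $s$ is therefore $\lesssim4^{-j\theta}\Gamma_Q\,t_j^{d/2-1}$. Summing over $Q$ and $j$ shows that the points which are exceptional at some time contribute $\lesssim X$ to $\int n$.

\emph{Step 4: The remaining points.}
Let $x\in Z_s$ be a good point which is not exceptional at any time. We claim that
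\begin{equation}\label{eq:slope}
s^2\lesssim P_1(u^2)(x).
\end{equation}
For $t\in[\eta^2,1]$ define $L_\pm=\log(H_\pm/\sigma^2)$ and $\Lambda_\pm=2tD_\pm/H_\pm$. By Step 2 we have $L_\pm\ge-C$. The numbers $\Lambda_\pm$ are the Gaussian Rayleigh quotients of the functions $z\mapsto u_\pm(x+\sqrt{2t}\,z)$, so Lemma~\ref{lem:gauss} applies to them. The two inequalities in \eqref{eq:ode} become
\begin{equation}\label{eq:L}
tL_\pm'\ge\Lambda_\pm-\frac{2tP_tq(x)}{H_\pm}-2t,\qquad tL_\pm'\ge\tfrac56\Lambda_\pm-2t .
\end{equation}
The second of these and $M_0\Lambda_\pm+\Lambda_\mp\ge4$ imply $t(M_0L_\pm+L_\mp)'\ge3-Ct$. Integration from $\eta^2$ gives
\[
M_0L_\pm(t)+L_\mp(t)\ge3\log\tau-C .
\]
If $H(t)\le\tau^{4\theta}\sigma^2$, then one of the numbers $L_\pm(t)$ is at most $4\theta\log\tau$. Since $4\theta(M_0-1)\le1$, at every such time we have
\begin{equation}\label{eq:sum}
L_+(t)+L_-(t)\ge2\log\tau-C .
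\end{equation}

Let $t_*$ be the largest $t\in[4\eta^2,1]$ for which $H(t)\le\tau^{4\theta}\sigma^2$. If there is no such $t$, let $t_*=4\eta^2$. In both cases \eqref{eq:sum} holds at $t_*$. For $t\in(t_*,1]$ the first condition in \eqref{eq:exc} is satisfied, so the second one fails. The first inequality in \eqref{eq:L} and $\Lambda_++\Lambda_-\ge2$ now give
\[
t(L_++L_-)'\ge2-4\tau^{-\theta}-4t,\qquad t_*<t\le1 .
\]
The last two terms have bounded integrals with respect to $dt/t$. Thus \eqref{eq:sum} also holds at $t=1$, with a larger constant. This means that $H_+(1)H_-(1)\gtrsim\sigma^4\eta^{-4}=s^4$, and \eqref{eq:slope} follows.

Finally, divide $\R^d$ into unit cubes $Q$ and denote $S_Q^2=\sup_QP_1(u^2)$. Then $\sum_QS_Q^2\lesssim\norm u^2$. If $Q$ contains a point of $Z_s$ of the type considered in this step, then $s\lesssim S_Q$ by \eqref{eq:slope}, and $\int_Qn_s\lesssim\eta sS_Q$ by \eqref{eq:cube} with $T=1$. Summing over $s$ and $Q$ shows that these points contribute $\lesssim\eta\norm u^2$ to $\int n$. Together with \eqref{eq:bad} and Step 3 this proves \eqref{eq:goal}.
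\end{proof}

\subsection{The Interpolation Inequality}

We can now prove \eqref{eq:introineq} in a form which improves at high energies.

\begin{theorem}\label{thm:ineq}
Let $u\in H^2(\R^d)$ be supported in a closed ball of radius $R$, let $E\in\R$, and denote $g=\Delta u+Eu$. Then
\[
\norm u^2\lesssim\frac{R^3}{(1+R^2E_+)^{3/4}}\Bigl(\int\abs u\abs g\Bigr)^{1/2}\norm g .
\]
\end{theorem}

\begin{proof}
By translation and scaling we can take the ball to be the closed unit ball. Since $E$ is real, it suffices to consider the real and imaginary parts of $u$ separately. Both sides are continuous in $H^2$, so after mollification we can assume that $u\in C_c^\infty(B(0,2))$ is real-valued and $\norm u=1$. Denote
\[
X=\int\abs{ug},\qquad Y=\norm g^2,\qquad\zeta=(XY)^{1/3}.
\]
We have to show that $\zeta\gtrsim(1+E_+)^{1/2}$. Note that $X^2\le Y$, and therefore $X\le\zeta$.

Let $\lambda_0$ be the first Dirichlet eigenvalue of $B(0,2)$. If $E\le\lambda_0/2$, then $\zeta\ge X\ge\norm{\nabla u}^2-E\ge\lambda_0/2$ and the claim holds. Assume now that $E=k^2>\lambda_0/2$ with $k>0$. Integration by parts gives Rellich's identity
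\begin{equation}\label{eq:rellich}
k^2=-\int g\,\Bigl(x\cdot\nabla u+\frac{d-2}2u\Bigr)\le2\int\abs g\abs{\nabla u}+dX .
\end{equation}
In particular $Y>0$. Also $X>0$, because otherwise the continuous function $g$ would vanish on $\supp u$ and hence everywhere.

For $\eta>0$ we split the last integral in \eqref{eq:rellich} according to whether $\abs u>\eta\abs{\nabla u}$ or not. The Cauchy--Schwarz inequality and Proposition~\ref{prop:zero} imply
\[
\int\abs g\abs{\nabla u}\lesssim\frac X\eta+(\eta k^3Y)^{1/2}+(XY)^{1/2}+\eta Y .
\]
With the choice $\eta=\min\{(X/Y)^{1/2},(X^2/(k^3Y))^{1/3}\}$ the right-hand side is $\lesssim\zeta^{3/2}+k\zeta$. Since $k\gtrsim1$, \eqref{eq:rellich} yields $k^2\lesssim\zeta^{3/2}+k\zeta$. Thus $\zeta\gtrsim\min\{k^{4/3},k\}\gtrsim k$.
\end{proof}

\begin{remark}
The dependence on $R$ and on $E\ge0$ is sharp. If $0\ne\chi\in C_c^\infty(B(0,1))$ is real-valued and $u(x)=\chi(x/R)e^{i\sqrt Ex_1}$, then the two sides in Theorem~\ref{thm:ineq} are comparable.
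\end{remark}

\section{Stability for Large Gains}\label{sec:gain}

In this section Assumption~\ref{ass} is in force. For $\mu\ge1$ and $E\in\R$ we denote
\[
\Theta(\mu,E)=\mu^{1/2}(1+E_+)^{-3/4}+\mu^{-1}\le2\mu^{1/2}.
\]
We begin with a Hautus-type estimate, which does not involve the damping.

\begin{theorem}\label{thm:hautus}
Let $\mu\ge1$, $E\in\R$ and $u\in D(A)$, and denote $F=(A-E)u$. Then
\[
\norm u^2\lesssim\Theta(\mu,E)\Bigl(\int_\Omega\abs u\abs F+\frac1\mu\norm F^2+\mu\int_{\Omega\setminus K}\abs u^2\Bigr).
\]
\end{theorem}

\begin{proof}
Denote the expression in parentheses by $J$. Let $\kappa=(1+E_+)^{1/2}$ and $W=\int_{\Omega\setminus K}\abs u^2\le J/\mu$. Choose $\chi\in C_c^\infty(\Omega)$ with $\chi=1$ near $K$, and $\psi\in C_c^\infty(\Omega\setminus K)$ with $\psi=1$ on $\supp\nabla\chi$, both with values in $[0,1]$. Multiplying $-\Delta u=Eu+F$ by $\psi^2\bar u$ and integrating by parts gives $\norm{\psi\nabla u}^2\lesssim\kappa^2W+J$. The function $h=2\nabla\chi\cdot\nabla u+u\Delta\chi$ is supported in $\Omega\setminus K$, and it follows that
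\[
\norm h^2\lesssim(1+\kappa^2/\mu)J .
\]
The function $v=\chi u$ belongs to $H^2(\R^d)$, and $g=\Delta v+Ev=h-\chi F$. Therefore
\[
\int\abs v\abs g\le J+W^{1/2}\norm h\lesssim(1+\kappa/\mu)J,\qquad\norm g^2\lesssim\mu(1+\kappa/\mu)^2J .
\]
Theorem~\ref{thm:ineq} implies
\[
\norm v^2\lesssim\kappa^{-3/2}\mu^{1/2}(1+\kappa/\mu)^{3/2}J\lesssim\Theta(\mu,E)J .
\]
The claim follows from $\norm u^2\le\norm v^2+W$.
\end{proof}

The next theorem is our main result on \eqref{eq:Sch}. The solutions of this equation are given by the contraction semigroup $T_\mu(t)$ generated by $-iA-\mu b$.

\begin{theorem}\label{thm:gain}
For all $\mu\ge1$ and $E\in\R$ the operators $A-E\pm i\mu b$ are boundedly invertible, and
\[
\norm{(A-E\pm i\mu b)^{-1}}\lesssim\Theta(\mu,E).
\]
Moreover, there exists $c>0$, depending only on $d$, $\Omega$, $K$ and $\beta$, such that
\[
\norm{T_\mu(t)}\le e^{\pi/2}e^{-ct/\sqrt\mu},\qquad t\ge0,\quad\mu\ge1 .
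\]
\end{theorem}

\begin{proof}
Let $u\in D(A)$ and $f=(A-E\pm i\mu b)u$. The imaginary part of $\langle f,u\rangle$ gives $\mu\int b\abs u^2\le\norm f\norm u$. For $F=f\mp i\mu bu$ we obtain, using $b^2\le b$,
\[
\int\abs u\abs F\le2\norm f\norm u,\qquad\frac{\norm F^2}\mu\le\frac{2\norm f^2}\mu+2\norm f\norm u,\qquad\mu\int_{\Omega\setminus K}\abs u^2\le\frac{\norm f\norm u}\beta .
\]
Write $\Theta=\Theta(\mu,E)$. Since $\mu^{-1}\le\Theta$, Theorem~\ref{thm:hautus} implies $\norm u^2\lesssim\Theta\norm f\norm u+\Theta^2\norm f^2$, and thus $\norm u\lesssim\Theta\norm f$. The two operators $A-E\pm i\mu b$ are adjoints of each other, so both are boundedly invertible. The last claim follows from Theorem~\ref{thm:Wei}, because $i\omega+iA+\mu b=i(A+\omega-i\mu b)$.
\end{proof}

\begin{remark}
In relation to the question in~\cite{CO26}, Theorem~\ref{thm:gain} shows that the optimal decay rate of \eqref{eq:Sch} is never $O(\mu^{-1})$ under Assumption~\ref{ass}. The constants are uniform in $b$, so the bound also holds if $b$ is redesigned inside $K$ for each value of $\mu$.
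\end{remark}

\section{Polynomial Stability on Cylinders}\label{sec:cyl}

Let $N$ be a compact Riemannian manifold of positive dimension. If $N$ has a boundary, we impose Dirichlet or Neumann conditions on it. Let $(e_j)_j$ be an orthonormal basis of eigenfunctions of $-\Delta_N$ with eigenvalues $\nu_j\ge0$. On $L^2(\Omega\times N)$ we consider the self-adjoint operator
\[
S=A\otimes I+I\otimes(-\Delta_N).
\]
The following theorem contains \eqref{eq:wave} as the case $a=b$.

\begin{theorem}\label{thm:wave}
Let Assumption~\ref{ass} hold and suppose that $A$ has compact resolvent. Let $a\in L^\infty(\Omega\times N)$ satisfy
\[
c_1b(x)\le a(x,y)\le c_2b(x)
\]
for some $c_1,c_2>0$. Then
\[
\norm{(S-\lambda^2+i\lambda a)^{-1}}\le C\abs\lambda^{1/2},\qquad\lambda\in\R,\quad\abs\lambda\ge1,
\]
where $C$ depends only on $d$, $\Omega$, $K$, $\beta$, $c_1$ and $c_2$. The solutions of $w''+Sw+aw'=0$ satisfy \eqref{eq:rate} with $\alpha=2/3$.
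\end{theorem}

\begin{proof}
In this proof the constants may also depend on $c_1$ and $c_2$. Let $\mu=\abs\lambda\ge1$ and $u\in D(S)$. Denote $f=(S-\lambda^2+i\lambda a)u$ and $F=f-i\lambda au$. If $u=\sum_ju_j\otimes e_j$ and $F=\sum_jF_j\otimes e_j$, then $u_j\in D(A)$ and $F_j=(A-(\lambda^2-\nu_j))u_j$. We write $\abs{u(x)}_N$ for the norm of $u(x,\cdot)$ in $L^2(N)$. Applying Theorem~\ref{thm:hautus} to each $u_j$ and using the Cauchy--Schwarz inequality in $j$, we get
\begin{equation}\label{eq:summed}
\norm u^2\lesssim\mu^{1/2}\Bigl(\int_\Omega\abs u_N\abs F_N+\frac1\mu\norm F^2+\mu\int_{\Omega\setminus K}\abs u_N^2\Bigr).
\end{equation}
The imaginary part of $\langle f,u\rangle$ and the lower bound for $a$ imply
\[
c_1\mu\int_\Omega b\,\abs u_N^2\le\norm f\norm u ,
\]
and the upper bound for $a$ implies $\abs F_N\le\abs f_N+c_2\mu b\abs u_N$. Hence the expression in parentheses in \eqref{eq:summed} is $\lesssim\norm f\norm u+\mu^{-1}\norm f^2$, and $\norm u\lesssim\mu^{1/2}\norm f$. Replacing $\lambda$ by $-\lambda$ gives the same estimate for the adjoint. This proves the resolvent bound.

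The operator $S$ has compact resolvent. If $S\varphi=E\varphi$ and $a^{1/2}\varphi=0$, then each component $\varphi_j$ satisfies $(A-(E-\nu_j))\varphi_j=0$ and vanishes on $\Omega\setminus K$. Thus $\varphi=0$ by Theorem~\ref{thm:hautus}. The decay rate now follows from Theorem~\ref{thm:AL}.
\end{proof}

\begin{remark}
When $d\ge2$, the positivity of $b$ outside $K$ is stronger than the geometric control condition in the cross-section. We use it to apply the Euclidean multiplier in \eqref{eq:rellich}. Our proof does not decide whether Theorems~\ref{thm:gain} and~\ref{thm:wave} remain true under geometric control alone.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{Invariant Damping on a Torus}

Let $\T=\R/2\pi\Z$. We take $\Omega=(0,2\pi)^d$ with periodic boundary conditions and $N=\T^m$, where $d,m\ge1$. Let $a=a(x)\ge0$ be any bounded measurable function on $\T^d$ which is bounded away from zero near the faces of the cube. Theorem~\ref{thm:wave} with $b=a/\norm a_\infty$ gives the rate $t^{-2/3}$ on $\T^{d+m}$.

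If $d=1$, any interval can be translated so that it contains $0$. Thus on $\T^2$ the rate $t^{-2/3}$ holds for \emph{every} bounded damping $a(x)\ge0$ which is bounded away from zero on some interval. The slower rates found in~\cite{KW22} therefore cannot be produced by bounded dampings of this form.

\subsection{Optimality of the Exponents}

Suppose that $\Omega$ contains the closure of $B(0,R)$, and let $b=\one_{\Omega\setminus B(0,R)}$. For small $\delta>0$ let $\varphi_\delta$ be the normalised positive first Dirichlet eigenfunction of $B(0,R+\delta)$, extended by zero, and let $E_\delta$ be its eigenvalue. Then $(\Delta+E_\delta)\varphi_\delta$ is a multiple of the surface measure on $\partial B(0,R+\delta)$. This multiple, the Lipschitz constant of $\varphi_\delta$, and $E_\delta$ are bounded as $\delta\to0$.

Let $u$ be the convolution of $\varphi_\delta$ with a standard mollifier supported in $B(0,\delta)$. Then $u\in C_c^\infty(\Omega)$ and $\norm u\to1$ as $\delta\to0$. Both $(\Delta+E_\delta)u$ and $bu$ are supported in the shell $R\le\abs x\le R+2\delta$, where they are $O(\delta^{-1})$ and $O(\delta)$, respectively. If $\mu$ is comparable to $\delta^{-2}$, the function $f=(A-E_\delta\pm i\mu b)u$ therefore satisfies $f=b^{1/2}f$ and $\norm f^2=O(\delta^{-1})$. Lemma~\ref{lem:pass} gives $\norm u^2\le\mu^{-1}\norm{(A-E_\delta\pm i\mu b)^{-1}}\norm f^2$, and hence
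\begin{equation}\label{eq:lower}
\norm{(A-E_\delta\pm i\mu b)^{-1}}\ge c\mu^{1/2}
\end{equation}
for some $c>0$ and all small $\delta$. Thus the exponent in \eqref{eq:introres} is optimal. Moreover, a bound $\norm{T_\mu(t)}\le Me^{-\gamma t}$ implies that the left-hand side of \eqref{eq:lower} is at most $M/\gamma$, so it requires $\gamma\le Mc^{-1}\mu^{-1/2}$.

For the wave equation with $a=b$ we choose $\delta=\nu_j^{-1/4}$ and $\lambda_j=(\nu_j+E_\delta)^{1/2}$ for large $j$. On the reducing subspace $L^2(\Omega)\otimes e_j$ the operator $S-\lambda_j^2+i\lambda_jb$ acts as $A-E_\delta+i\lambda_jb$. By \eqref{eq:lower} the norm of its inverse is at least $c\lambda_j^{1/2}$. Theorem~\ref{thm:AL} shows that \eqref{eq:rate} fails for every $\alpha>2/3$. For $d=1$ this is the obstruction found by Nonnenmacher in~\cite{AL14}.

\subsection{Large Real Potentials}

Theorem~\ref{thm:hautus} also applies to the self-adjoint operators $A+\mu b$. Suppose that $(A+\mu b)u=Eu$ with $\norm u=1$ and $\mu\ge1$. Then $F=-\mu bu$, and all three terms in the theorem are $\lesssim\mu\int b\abs u^2$. Consequently
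\[
\int_\Omega b\,\abs u^2\gtrsim\mu^{-3/2}.
\]
Assume that $A$ has compact resolvent and let $E_n(\mu)$ be the $n$th eigenvalue of $A+\mu b$. This function of $\mu$ is Lipschitz continuous. By analytic perturbation theory, for almost every $\mu$ its derivative equals $\int b\abs u^2$ for a corresponding normalised eigenfunction $u$. Integration gives
\[
\lim_{\mu'\to\infty}E_n(\mu')-E_n(\mu)\gtrsim\mu^{-1/2},\qquad\mu\ge1,
\]
uniformly in $n$. In the large coupling limit the rate $\mu^{-1}$ can occur for potentials which are measures~\cite{BB08}. Under Assumption~\ref{ass}, no bounded potential gives convergence faster than $\mu^{-1/2}$.

\appendix

\section{Auxiliary Lemmas}\label{app}

The first lemma is a standard form of the maximal inequality.

\begin{lemma}\label{lem:max}
For every pair $(f,w)$ of nonnegative functions in $L^1(\R^d)$ there is an open set $\mathcal B$ such that $\int_{\mathcal B}w\le C_d\int f$, and $P_tf(x)\le P_tw(x)$ for all $x\notin\mathcal B$ and $t>0$.
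\end{lemma}

\begin{proof}
Let $\mathcal B$ be the set of $x$ for which $\int_{B(x,r)}f>\int_{B(x,r)}w$ for some $r>0$. This set is open, and on a compact subset $\mathcal C\subset\mathcal B$ the radii can be chosen to be bounded. By the Besicovitch covering theorem, $\mathcal C$ is covered by such balls with overlap at most $C_d$. Hence $\int_{\mathcal C}w\le C_d\int f$, which proves the first claim. The second claim holds because the heat kernel is a positive superposition of indicator functions of balls centred at the origin.
\end{proof}

The first inequality in the next lemma is the Gaussian Friedland--Hayman inequality of Beckner, Kenig and Pipher, see~\cite[Ch.~12]{CS05} and~\cite[Sec.~3]{BJ21}. We recall its derivation.

\begin{lemma}\label{lem:gauss}
Let $\gamma$ be the standard Gaussian measure on $\R^d$, and let $f_+$ and $f_-$ be nonzero compactly supported Lipschitz functions with $f_+f_-=0$. Denote $\Lambda_\pm=\int\abs{\nabla f_\pm}^2d\gamma\big/\!\int f_\pm^2\,d\gamma$ and $M_0=8e^8$. Then
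\[
\Lambda_++\Lambda_-\ge2\qquad\text{and}\qquad M_0\Lambda_\pm+\Lambda_\mp\ge4 .
\]
\end{lemma}

\begin{proof}
Denote $p_\pm=\gamma(\{f_\pm\ne0\})$, so that $p_++p_-\le1$. Let $\lambda(r)$ be the infimum of the Gaussian Rayleigh quotient over functions vanishing outside the half-space $\{z_1>r\}$. By Ehrhard's inequality~\cite{Ehr84}, half-spaces minimise this infimum among open sets of given Gaussian measure. If $r$ is chosen so that $\gamma(\{z_1>r\})=p_+$, we thus have $\Lambda_+\ge\lambda(r)$ and $\Lambda_-\ge\lambda(-r)$. The number $\lambda(r)$ is the first Dirichlet eigenvalue of $-\partial_z^2+(z+r)^2/4-1/2$ on $(0,\infty)$. The potential is jointly convex in $(z,r)$, so $\lambda$ is convex by~\cite{BL76}. Since $\lambda(0)=1$, the first claim follows.

The logarithmic Sobolev inequality~\cite{Gro75} states that $\int f^2\log f^2\,d\gamma\le2\int\abs{\nabla f}^2d\gamma$ when $\int f^2d\gamma=1$. Together with Jensen's inequality it gives $p_\pm\ge e^{-2\Lambda_\pm}$. If $\Lambda_\mp<4$, then
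\[
1-2\Lambda_\pm\le e^{-2\Lambda_\pm}\le1-e^{-8},
\]
and hence $M_0\Lambda_\pm\ge4$.
\end{proof}

The last lemma is a well-known consequence of the dissipation identity. Estimates of this kind are used systematically in~\cite{CPSST23}.

\begin{lemma}\label{lem:pass}
Let $S$ be self-adjoint, let $b\ge0$ be bounded, and let $\mu>0$. If $\mathcal R=(S\pm i\mu b)^{-1}$ exists and is bounded, then $\norm{\mathcal Rb^{1/2}}^2\le\mu^{-1}\norm{\mathcal R}$.
\end{lemma}

\begin{proof}
If $v=\mathcal R^*f$, then $(S\mp i\mu b)v=f$. The imaginary part of $\langle f,v\rangle$ gives $\mu\norm{b^{1/2}v}^2\le\norm f\norm v\le\norm{\mathcal R}\norm f^2$. The claim follows by taking adjoints.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF84} H.~W. Alt, L.~A. Caffarelli and A.~Friedman. Variational problems with two phases and their free boundaries. \emph{Trans. Amer. Math. Soc.}, 282:431--461, 1984.

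\bibitem{AL14} N.~Anantharaman and M.~L\'eautaud. Sharp polynomial decay rates for the damped wave equation on the torus. With an appendix by S.~Nonnenmacher. \emph{Anal. PDE}, 7:159--214, 2014.

\bibitem{BJ21} T.~Beck and D.~Jerison. The Friedland--Hayman inequality and Caffarelli's contraction theorem. arXiv:2102.00571, 2021.

\bibitem{BB08} A.~Ben~Amor and J.~F. Brasche. Sharp estimates for large coupling convergence with applications to Dirichlet operators. \emph{J. Funct. Anal.}, 254:454--475, 2008.

\bibitem{BT10} A.~Borichev and Y.~Tomilov. Optimal polynomial decay of functions and operator semigroups. \emph{Math. Ann.}, 347:455--478, 2010.

\bibitem{BL76} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.}, 22:366--389, 1976.

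\bibitem{BH07} N.~Burq and M.~Hitrik. Energy decay for damped wave equations on partially rectangular domains. \emph{Math. Res. Lett.}, 14:35--47, 2007.

\bibitem{BZu15} N.~Burq and C.~Zuily. Laplace eigenfunctions and damped wave equation II: Product manifolds. arXiv:1503.05513, 2015.

\bibitem{BZ04} N.~Burq and M.~Zworski. Geometric control in the presence of a black box. \emph{J. Amer. Math. Soc.}, 17:443--471, 2004.

\bibitem{Caf93} L.~A. Caffarelli. A monotonicity formula for heat functions in disjoint domains. In \emph{Boundary Value Problems for Partial Differential Equations and Applications}, pages 53--60. Masson, Paris, 1993.

\bibitem{CJK02} L.~A. Caffarelli, D.~Jerison and C.~E. Kenig. Some new monotonicity theorems with applications to free boundary problems. \emph{Ann. of Math.}, 155:369--404, 2002.

\bibitem{CS05} L.~A. Caffarelli and S.~Salsa. \emph{A Geometric Approach to Free Boundary Problems}. American Mathematical Society, 2005.

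\bibitem{CPSST23} R.~Chill, L.~Paunonen, D.~Seifert, R.~Stahn and Y.~Tomilov. Nonuniform stability of damped contraction semigroups. \emph{Anal. PDE}, 16:1089--1132, 2023.

\bibitem{CO26} S.-E. Chorfi and M.~Ouzahra. Gain-independent exponential stability of contraction $C_0$-semigroups under nonnegative Miyadera--Voigt damping. arXiv:2612.34724, 2026.

\bibitem{DK20} K.~Datchev and P.~Kleinhenz. Sharp polynomial decay rates for the damped wave equation with H\"older-like damping. \emph{Proc. Amer. Math. Soc.}, 148:3417--3425, 2020.

\bibitem{Den26} Z.~Deng. Endpoint exclusion for bounded damping on the standard flat two-torus. arXiv:2611.26631, 2026.

\bibitem{Ehr84} A.~Ehrhard. In\'egalit\'es isop\'erim\'etriques et int\'egrales de Dirichlet gaussiennes. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 17:317--332, 1984.

\bibitem{Gro75} L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.}, 97:1061--1083, 1975.

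\bibitem{Kle19} P.~Kleinhenz. Stabilization rates for the damped wave equation with H\"older-regular damping. \emph{Comm. Math. Phys.}, 369:1187--1205, 2019.

\bibitem{KW22} P.~Kleinhenz and R.~P.~T. Wang. Sharp polynomial decay for polynomially singular damping on the torus. arXiv:2210.15697, 2022.

\bibitem{LL17} M.~L\'eautaud and N.~Lerner. Energy decay for a locally undamped wave equation. \emph{Ann. Fac. Sci. Toulouse Math.}, 26:157--205, 2017.

\bibitem{LR05} Z.~Liu and B.~Rao. Characterization of polynomial decay rate for the solution of linear evolution equation. \emph{Z. Angew. Math. Phys.}, 56:630--644, 2005.

\bibitem{Shi26} H.~Shin. From rough local mass to logarithmic spectral ladders for damped waves. arXiv:2606.15218, 2026.

\bibitem{SZ12} C.~D. Sogge and S.~Zelditch. Lower bounds on the Hausdorff measure of nodal sets II. \emph{Math. Res. Lett.}, 19:1361--1364, 2012.

\bibitem{Sta17} R.~Stahn. Optimal decay rate for the wave equation on a square with constant damping on a strip. \emph{Z. Angew. Math. Phys.}, 68:36, 2017.

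\bibitem{Wei21} D.~Wei. Diffusion and mixing in fluid flow via the resolvent estimate. \emph{Sci. China Math.}, 64:507--518, 2021.

\end{thebibliography}

\end{document}
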